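\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm,esint}

\providecommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1. }}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}

\title[The sharp gap for parabolic equations with $(p,q)$-growth]{The sharp gap bound for Lipschitz regularity of parabolic equations with $(p,q)$-growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the gradient flow $\partial_tu=\dv Df(\nabla u)$ of a scalar autonomous functional with $(p,q)$-growth, $2\le p\le q$, in dimension $n\ge2$. We prove that energy solutions are locally Lipschitz in space if $\frac qp\le1+\frac2{n-1}$, and that they can be unbounded as soon as this condition fails. Gradient bounds in terms of the energy were known for $q<p+\frac4{n+2}$ by work of B\"ogelein, Duzaar and Marcellini.
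\end{abstract}

\maketitle

\section{Introduction and main results}

This paper is concerned with the interior regularity of solutions to
\begin{equation}\label{eq}
\partial_tu=\dv Df(\nabla u)\qquad\mbox{in }\Omega_I:=\Omega\times I,
\end{equation}
where $\Omega\subset\R^n$, $n\ge2$, is a bounded domain and $I$ is a bounded open interval. Equation \eqref{eq} is the $L^2$-gradient flow of $\mathcal F[v]:=\int_\Omega f(\nabla v)\,dx$. We write $\jp z:=(1+|z|^2)^{1/2}$ and impose the following $(p,q)$-growth condition.

\begin{assumption}\label{ass}
We have $2\le p\le q<\infty$ and $f\in C^2(\R^n)$, and there are $0<m\le M<\infty$ with
\begin{equation*}
m\jp z^{p-2}|\xi|^2\le D^2f(z)\xi\cdot\xi\le M\jp z^{q-2}|\xi|^2\qquad\mbox{for all }z,\xi\in\R^n.
\end{equation*}
Moreover, $f(0)=0$ and $Df(0)=0$.
\end{assumption}

The last requirement is only a normalization, since \eqref{eq} does not change when an affine function is added to $f$. We call $n,m,M,p,q$ the \emph{data}.

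The basic question for such problems, going back to Marcellini \cite{Mar89,Mar91}, is how large the gap between $p$ and $q$ may be if gradients are to be locally bounded. Once they are, the equation is locally uniformly parabolic and the classical theory \cite{LSU} takes over. For local minimizers of $\mathcal F$, Marcellini obtained Lipschitz regularity if $\frac qp<1+\frac2n$. Bella and Sch\"affner \cite{BS20} improved this to $\frac qp<1+\frac2{n-1}$ for $n\ge3$, and Sch\"affner \cite{Sch24} did so for $n=2$. The known conditions for the evolution are considerably more restrictive. B\"ogelein, Duzaar and Marcellini \cite{BDM13a} proved:
\begin{itemize}
\item[(A)] If $q<p+\frac4n$, then weak solutions with $\nabla u\in L^q_{\rm loc}(\Omega_I)$ satisfy $\nabla u\in L^\infty_{\rm loc}(\Omega_I)$.
\item[(B)] If $q<p+\frac4{n+2}$, then the Cauchy--Dirichlet problem has a solution with $\nabla u\in L^\infty_{\rm loc}(\Omega_I)$.
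\end{itemize}
Their results also cover equations without variational structure. See \cite{BDM13b} for systems and \cite{DF20} for rough coefficients. Local boundedness of the solution itself was shown by Singer \cite{Sin16} for $\frac qp\le1+\frac2n$. To our knowledge, the optimal condition for \eqref{eq} was not known, either for the gradient or for the solution.

We determine this condition. The solutions we consider are weak solutions of locally finite energy which satisfy the local energy inequality. Throughout, we abbreviate
\begin{equation*}
\sigma:=Df(\nabla u),\qquad E(z):=Df(z)\cdot z .
\end{equation*}

\begin{definition}\label{def}
A function $u\in L^\infty_{\rm loc}(I;L^2_{\rm loc}(\Omega))\cap L^1_{\rm loc}(I;W^{1,1}_{\rm loc}(\Omega))$ is an energy solution of \eqref{eq} if $E(\nabla u)\in L^1_{\rm loc}(\Omega_I)$ and
\begin{equation}\label{energyineq}
\int_{\Omega_I}\eta\,G''(u)E(\nabla u)+G'(u)\,\sigma\cdot\nabla\eta-G(u)\,\partial_t\eta\le0
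\end{equation}
for all $0\le\eta\in C_c^\infty(\Omega_I)$ and all convex $G\in C^2(\R)$ with $G'$ and $G''$ bounded.
\end{definition}

The choice $G(s)=\pm s$ gives \eqref{eq} in the sense of distributions. Conversely, \eqref{energyineq} follows from \eqref{eq} if $f$ is even or if $\nabla u\in L^q_{\rm loc}$. In the range of Theorem~\ref{T:1}, local minimizers and $L^2$-gradient flows of $\mathcal F$ are energy solutions as well; see Lemma~\ref{L:examples}. Our two main results are the following.

\begin{theorem}\label{T:1}
Let $n\ge2$ and let Assumption~\ref{ass} hold with
\begin{equation}\label{gap}
\frac qp\le1+\frac2{n-1}.
\end{equation}
Then every energy solution of \eqref{eq} satisfies $u,\nabla u\in L^\infty_{\rm loc}(\Omega_I)$. If the inequality in \eqref{gap} is strict, the bounds on a compact set depend only on the data, on the distance of the set to $\partial\Omega_I$, and on an upper bound for $\sup_t\int_\Omega u^2+\int_{\Omega_I}E(\nabla u)$.
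\end{theorem}

\begin{theorem}\label{T:2}
Let $n\ge2$, $p\ge2$ and $\frac qp>1+\frac2{n-1}$. The integrand
\begin{equation}\label{modelf}
f(z)=\tfrac1p(\jp z^p-1)+\tfrac1q|z_n|^q
\end{equation}
satisfies Assumption~\ref{ass}, and on a suitable cylinder \eqref{eq} has an energy solution $u\in C(\overline I;L^2(\Omega))$ with $E(\nabla u)\in L^1(\Omega_I)$ such that neither $u$ nor $\nabla u$ is locally bounded.
\end{theorem}

\begin{remark}
Theorem~\ref{T:1} improves {\rm(A)} and {\rm(B)} for equation \eqref{eq} for all $n\ge2$ and $p\ge2$. The admissible gap $q-p\le\frac{2p}{n-1}$ now grows with $p$. For time-independent $u$, the theorem contains the Lipschitz regularity of minimizers proved in \cite{BS20,Sch24} for $\frac qp<1+\frac2{n-1}$. Thus the exponent found there is the exact threshold for the gradient flow. The example in Theorem~\ref{T:2} depends on time in an essential way, and we make no claim of optimality for minimizers. For those, the threshold for boundedness is the larger one $\frac1p-\frac1q\le\frac1{n-1}$, see \cite{HS21}.
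\end{remark}

Theorem~\ref{T:1} yields the following extension of (B).

\begin{corollary}\label{C}
Let Assumption~\ref{ass} hold with $\frac qp<1+\frac2{n-1}$ and let $I=(0,T)$. Suppose that $g\in L^q(I;W^{1,q}(\Omega))\cap C(\overline I;L^2(\Omega))$ and $\partial_tg\in L^{p'}(I;W^{-1,p'}(\Omega))$. Then \eqref{eq} has a weak solution $u\in g+L^p(I;W^{1,p}_0(\Omega))$ such that $\|(u-g)(t)\|_{L^2(\Omega)}\to0$ as $t\downarrow0$ and $\nabla u$ is locally H\"older continuous.
\end{corollary}

The main part of the proof of Theorem~\ref{T:1} deals with bounded solutions. For these we also obtain second order estimates with no restriction on the gap.

\begin{theorem}\label{T:3}
Let Assumption~\ref{ass} hold and let $u$ be a bounded energy solution of \eqref{eq}.
\begin{itemize}
\item[(i)] For all $2\le p\le q<\infty$, the functions $\partial_tu$, $Df(\nabla u)$ and $\jp{\nabla u}^{p-2}\nabla^2u$ belong to $L^2_{\rm loc}(\Omega_I)$, and $f(\nabla u)\in L^\infty_{\rm loc}(I;L^1_{\rm loc}(\Omega))$.
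\item[(ii)] If \eqref{gap} holds, then $\nabla u\in L^\infty_{\rm loc}(\Omega_I)$.
\end{itemize}
The bounds on a compact set depend only on the data, on $\|u\|_{L^\infty(\Omega_I)}$, on the distance of the set to $\partial\Omega_I$ and, in {\rm(i)}, on its diameter.
\end{theorem}

Let us explain the exponent and the method. For the integrand \eqref{modelf}, consider a bump of height $\mu$ and of unit length in the direction $x_n$. The three terms in the equation balance if the bump has width $r=\mu^{1-q/p}$ and lives for a time $\mu^{2-q}$. Its energy is then $\mu^2r^{n-1}$, which tends to zero as $\mu\to\infty$ exactly when \eqref{gap} fails. This leads to Theorem~\ref{T:2}, a parabolic relative of the examples of Giaquinta \cite{G87} and Marcellini \cite{Mar91}.

In \cite{BS20,HS21}, the number $n-1$ comes from Sobolev's inequality on well-chosen spheres. A parabolic version would require a supremum in time of integrals over a fixed sphere, which the energy does not provide. We use instead the shape of the sublevel sets of the convex conjugate $f^*$. If the equation can carry energy over a long distance, then such a set is long in one direction, so it can be thin in at most $n-1$ directions. This gives Lemma~\ref{L:sobolev} and local boundedness. The idea that the volume of sublevel sets governs boundedness is familiar from Cianchi's work \cite{Cia00} on anisotropic functionals.

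For the gradient bound, the main new tool is Proposition~\ref{P:stress}, a Gagliardo--Nirenberg type inequality for the stress $\sigma$. It estimates $\sigma$ in a space better than $L^2$ by $\|\sigma\|_{L^2}$, $\|\partial_tu\|_{L^2}$ and the modulus of continuity of $u$. We prove it by touching $u$ with rescaled translates of $f^*$, as in the Alexandrov--Bakelman--Pucci arguments of Cabr\'e \cite{Cab97} and Savin \cite{Sav07}. Such translates were used as comparison functions by Cellina \cite{Cel07}. The point is that the Jacobian of the contact map is at most one, up to a divergence and a quadratic error, whatever the ellipticity ratio of $f$.

We then raise the H\"older exponent of $u$ in finitely many steps. For this we combine Proposition~\ref{P:stress} with two known devices. One is a Caccioppoli inequality with $Df$ in place of $D^2f$ on the right-hand side (compare \cite{Choe92,CKP11}, and see \cite{DKK} for the role of the stress). The other is interpolation with H\"older norms (compare \cite{DM21}).

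\smallskip

Section~\ref{sec:prelim} collects auxiliary results. Theorem~\ref{T:3} is proved in Section~\ref{sec:T3}, Theorem~\ref{T:1} and Corollary~\ref{C} in Section~\ref{sec:T1}, and Theorem~\ref{T:2} in Section~\ref{sec:T2}.

\section{Preliminary lemmas}\label{sec:prelim}

Assumption~\ref{ass} is in force from now on. Unless stated otherwise, $c,C$ and the constants implicit in $\lesssim$ are positive and depend only on the data. Suprema in time are essential suprema. We set $Q_r:=B_r\times(-r^2,0)$ and
\begin{equation*}
q_*:=p\Bigl(1+\frac2{n-1}\Bigr).
\end{equation*}
Definition~\ref{def} is invariant under $u\mapsto r^{-1}u(x_0+rx,t_0+r^2t)$.

Let $f^*(\xi):=\sup_z(\xi\cdot z-f(z))$. Then $f^*\ge f^*(0)=0$, the map $Df$ is a diffeomorphism with inverse $Df^*$, and
\begin{equation}\label{growth}
|z|^2+|z|^p\lesssim f(z)\lesssim|z|^2+|z|^q,\qquad E(z)=f(z)+f^*(Df(z)).
\end{equation}
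It follows that
\begin{equation}\label{dual}
f^*(\xi)\lesssim|\xi|^{p'}\ \mbox{ for all }\xi,\qquad f^*(\xi)\ge c|\xi|^{q'}\ \mbox{ for }|\xi|\ge1,\qquad |z|+|z|^{p-1}\lesssim|Df(z)|.
\end{equation}
In particular, $E(\nabla u)\in L^1_{\rm loc}$ implies $\nabla u\in L^p_{\rm loc}$ and $\sigma\in L^{q'}_{\rm loc}$, so \eqref{energyineq} is meaningful. We first relate Definition~\ref{def} to other notions of solution.

\begin{lemma}\label{L:examples}
Let $u\in L^\infty_{\rm loc}(I;L^2_{\rm loc}(\Omega))\cap L^1_{\rm loc}(I;W^{1,1}_{\rm loc}(\Omega))$. Then $u$ is an energy solution in each of the following cases.
\begin{itemize}
\item[(i)] $E(\nabla u)\in L^1_{\rm loc}$, \eqref{eq} holds in the sense of distributions, and $\nabla u\in L^q_{\rm loc}$ or $f$ is even.
\item[(ii)] $u\in L^q_{\rm loc}$, $\partial_tu\in L^2_{\rm loc}$, $f(\nabla u)\in L^1_{\rm loc}$, and for a.e.\ $t$ and all compactly supported $\varphi\in W^{1,1}(\Omega)\cap L^2(\Omega)$,
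\begin{equation}\label{minimal}
\int_{\supp\varphi}f(\nabla u(t))\le\int_{\supp\varphi}f(\nabla u(t)+\nabla\varphi)+\partial_tu(t)\,\varphi.
\end{equation}
\end{itemize}
\end{lemma}

Under \eqref{gap} we have $W^{1,p}_{\rm loc}\subset L^q_{\rm loc}$. Hence (ii) covers local minimizers of $\mathcal F$. It also covers the gradient flows of $\mathcal F$ in the sense of \cite{Bre73}, along which $\mathcal F$ is nonincreasing.

\begin{proof}
(i) Let the index $\e$ denote mollification in space and time. Since $\partial_tu_\e=\dv\sigma_\e$, \eqref{energyineq} holds with equality if $u,\sigma,E(\nabla u)$ are replaced by $u_\e,\sigma_\e,\sigma_\e\cdot\nabla u_\e$. It suffices to show that $\sigma_\e\cdot\nabla u_\e\to E(\nabla u)$ in $L^1_{\rm loc}$. This is clear if $\nabla u\in L^q_{\rm loc}$. If $f$ is even, it follows from Vitali's theorem, because $|\sigma_\e\cdot\nabla u_\e|\le f^*(\sigma_\e)+f(\nabla u_\e)\le(E(\nabla u))_\e$ by Jensen's inequality.

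(ii) Fix $t$. Suppose first that $G''$ lies between two positive constants and that $\eta=\zeta^q$ with $0\le\zeta\in C_c^\infty(\Omega)$. Constants may depend on $G$ and $\zeta$. On $\{\eta>0\}$ set $a:=\eta G''(u)$ and $b:=-G'(u)\nabla\eta/a$. By \eqref{growth}, $a\,(f(b)+f(2b))\lesssim1+|u|^q$. The function $\varphi:=-\e\eta G'(u)$ has $\nabla\varphi=\e a(b-\nabla u)$. For small $\e$, convexity gives
$$\e^{-1}\bigl(f(\nabla u+\nabla\varphi)-f(\nabla u)\bigr)\le af(b).$$
Hence \eqref{minimal} and Fatou's lemma yield
\begin{equation}\label{slice}
\int_\Omega\bigl(\eta G''(u)E(\nabla u)+G'(u)\sigma\cdot\nabla\eta\bigr)+\eta\,G'(u)\partial_tu\le0 .
\end{equation}
The bracket equals $a\,\sigma\cdot(\nabla u-b)\ge\frac a2E(\nabla u)-\frac a2f(2b)$. Thus $\int\eta E(\nabla u)\lesssim\int_{\supp\zeta}(1+|u|^q+|\partial_tu|^2)$. So $E(\nabla u)\in L^1_{\rm loc}(\Omega_I)$, and all terms in \eqref{slice} are separately integrable.

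For $G$ and $\eta$ as in Definition~\ref{def}, apply \eqref{slice} to $G(s)+\delta s^2$ and $\eta(\cdot,t)+\delta\chi^q$, where $\chi$ is a cut-off function equal to one near $\supp\eta(\cdot,t)$. Then let $\delta\to0$ and integrate in time.
\end{proof}

The next lemma contains the Caccioppoli inequalities that we need.

\begin{lemma}\label{L:cacc}
Let $f$ be smooth and let $u$ be a smooth solution of \eqref{eq} near $\overline{Q_1}$. Set $W:=\jp{\nabla u}$ and $S:=1+|\sigma|$. For $\frac12\le\rho<R\le1$ and $\beta\ge0$,
\begin{gather}
\sup_{-\rho^2<t<0}\int_{B_\rho}f(\nabla u)+\int_{Q_\rho}|\partial_tu|^2\lesssim\frac1{(R-\rho)^2}\int_{Q_R}|\sigma|^2,\label{cacct}\\
\sup_{-\rho^2<t<0}\int_{B_\rho}W^{\beta+2}+\int_{Q_\rho}W^{\beta+p-2}|\nabla^2u|^2\lesssim\frac{(\beta+2)^3}{(R-\rho)^2}\min\Bigl\{\int_{Q_R}W^{\beta+q},\int_{Q_R}S^2W^{\beta+2-p}\Bigr\}.\label{caccx}
\end{gather}
\end{lemma}

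\begin{proof}
Let $0\le\zeta\le1$ equal one on $Q_\rho$ and vanish near the parabolic boundary of $Q_R$, with $|\nabla\zeta|^2+|\nabla^2\zeta|+|\partial_t\zeta|\lesssim(R-\rho)^{-2}$. Testing \eqref{eq} with $\zeta^2\partial_tu$ gives
$$\frac d{dt}\int\zeta^2f(\nabla u)+\int\zeta^2|\partial_tu|^2=\int f(\nabla u)\,\partial_t\zeta^2-2\zeta\,\partial_tu\,\sigma\cdot\nabla\zeta .$$
Since $f(\nabla u)\le\sigma\cdot\nabla u\lesssim|\sigma|^2$, we obtain \eqref{cacct}.

Put $A:=D^2f(\nabla u)$ and $u_k:=\partial_ku$, so that $\partial_tu_k=\dv(A\nabla u_k)$. We test with $\zeta^2W^\beta u_k$, sum over $k$, and drop the nonnegative term $\beta\zeta^2W^\beta A\nabla W\cdot\nabla W$:
$$\frac d{dt}\int\frac{\zeta^2W^{\beta+2}}{\beta+2}+\sum_k\int\zeta^2W^\beta A\nabla u_k\cdot\nabla u_k\le\int\frac{W^{\beta+2}\partial_t\zeta^2}{\beta+2}+J,\qquad J:=-\sum_k\int W^\beta u_k\,A\nabla u_k\cdot\nabla\zeta^2 .$$
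Estimating $J$ with the Cauchy--Schwarz inequality for $A$ and $|A|\lesssim W^{q-2}$ gives the first bound in \eqref{caccx}. For the second, we use $A\nabla u_k=\partial_k\sigma$ and integrate by parts:
\begin{align*}
J&=\int\dv(W^\beta\nabla u)\,\sigma\cdot\nabla\zeta^2+W^\beta\,\nabla^2(\zeta^2)\nabla u\cdot\sigma\\
&\le\frac m2\int\zeta^2W^{\beta+p-2}|\nabla^2u|^2+C\frac{(\beta+2)^2}{(R-\rho)^2}\int_{B_R}\bigl(|\sigma|^2W^{\beta+2-p}+|\sigma|W^{\beta+1}\bigr).
\end{align*}
Finally, $W\le W^{p-1}\lesssim S$ by \eqref{dual}, so $W^{\beta+2}+|\sigma|W^{\beta+1}\lesssim S^2W^{\beta+2-p}$.
\end{proof}

We write H\"older exponents as $1-\frac1\theta$ with $\theta\ge1$. The value $\theta=1$ stands for a bound on the oscillation. The following interpolation inequality is of a well-known type.

\begin{lemma}\label{L:interp}
Let $0<\rho<R\le1$, $\theta\ge1$ and $b\ge0$. Let $v\in C^2(\overline{B_R})$ satisfy $|v(x)-v(y)|\le H|x-y|^{1-1/\theta}$ for $x\ne y$. Then
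$$\int_{B_\rho}\jp{\nabla v}^{2b+2+2\theta}\le C(n,b,\theta,H,R-\rho)\Bigl(1+\int_{B_R}\jp{\nabla v}^{2b}|\nabla^2v|^2\Bigr).$$
\end{lemma}

\begin{proof}
Let $x\in B_\rho$ be such that $\lambda:=|\nabla v(x)|$ is so large that $r:=(2nH/\lambda)^\theta<R-\rho$. By the divergence theorem, $|\fint_{B_r(x)}\nabla v|\le nHr^{-1/\theta}=\frac\lambda2$. Set $V:=\jp{\nabla v}^b\nabla v$. From $|\jp z^bz-\jp{z'}^bz'|\ge\frac12\jp z^b|z-z'|$ we get
$$\tfrac14\lambda^{b+1}\le\fint_{B_r(x)}|V(x)-V(y)|\,dy\le C(n)\,r\,\mathcal M(|\nabla V|1_{B_R})(x),$$
where $\mathcal M$ is the Hardy--Littlewood maximal operator. Hence $\lambda^{b+1+\theta}\le C\mathcal M(|\nabla V|1_{B_R})(x)$. We square, integrate, and use that $\mathcal M$ is bounded on $L^2$.
\end{proof}

The last lemma of this section replaces the Sobolev inequality on spheres.

\begin{lemma}\label{L:sobolev}
Assume \eqref{gap} and set $N:=q+\frac p{n-1}$. There is $c_0=c_0(n)>0$ with the following property. Let $0<\rho<R\le1$ and $w\in W^{1,1}(B_R)$. Let $Y,\ell>0$ and $0<\delta\le R-\rho$ satisfy
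$$\int_{B_R}w_+^2\le Y\le c_0\,\delta^n\ell^2.$$
Then
\begin{equation}\label{sobolev}
\int_{B_\rho\cap\{w>2\ell\}}\bigl(|Df(\nabla w)|\,w+w^2\bigr)\lesssim\delta\Bigl(1+\delta^{-N}\bigl(\ell^{2-q_*}+\ell^{q-q_*}\bigr)Y^{\frac p{n-1}}\Bigr)\int_{B_R\cap\{w>\ell\}}E(\nabla w).
\end{equation}
\end{lemma}

\begin{proof}
Fix $d\ge\ell$ and put $a:=Y/d^2$, so that $|\{w>d\}|\le a\le c_0\delta^n$. With a small constant $c_1$ depending on the data, define
$$\Phi:=\max_{|z|\le d/\delta}f(z),\qquad s:=\min\Bigl\{\Phi,\ c_1d^p\Bigl(\frac\delta a\Bigr)^{\frac p{n-1}}\Bigr\},\qquad Z:=\Bigl\{h\in\overline{B_\delta}\,:\,f^*\Bigl(\frac{2s}dh\Bigr)\le s\Bigr\}.$$

\step1 We claim that the convex set $Z$ has volume $|Z|\ge2a$.

By \eqref{dual}, $Z$ contains the ball about the origin of radius $r:=\min\{\delta,c\,d\,s^{-1/p}\}$. Choose $z_0$ with $|z_0|\le d/\delta$ and $f(z_0)=\Phi$. Then $E(z_0)\ge s$ and $E(z_0)\ge f^*(Df(z_0))$. By convexity of $f^*$, the vector $\xi:=s\,Df(z_0)/E(z_0)$ therefore satisfies $f^*(\xi)\le s$. Moreover $\xi\cdot z_0=s$, so $|\xi|\ge s\delta/d$. Thus $Z$ contains a vector of length $\delta/2$, and
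$$|Z|\ge c(n)\,\delta r^{n-1}\ge\min\bigl\{c(n)\delta^n,\ c\,c_1^{-\frac{n-1}p}a\bigr\}.$$
The claim follows if $c_0$ and $c_1$ are small.

\step2 We claim that
\begin{equation}\label{levelset}
s\,|B_\rho\cap\{w>2d\}|\le2\int_{B_R\cap\{d<w<2d\}}f(\nabla w).
\end{equation}
Let $\tilde w:=\min\{\max\{w,d\},2d\}$. For a.e.\ pair $(x,h)\in B_\rho\times Z$ with $w(x)>2d$ and $w(x-h)\le d$, Young's inequality gives
$$d=\int_0^1\nabla\tilde w(x-\tau h)\cdot h\,d\tau\le\frac d{2s}\Bigl(\int_0^1f(\nabla\tilde w(x-\tau h))\,d\tau+s\Bigr).$$
Hence $\int_0^1f(\nabla\tilde w(x-\tau h))\,d\tau\ge s$ for such pairs. By Step~1, for every $x\in B_\rho$ the condition $w(x-h)\le d$ holds for at least half of the $h\in Z$. Integrating in $x$ and $h$, we obtain \eqref{levelset}.

\step3 Conclusion.

We have $\frac d\delta|\xi|\le f^*(\xi)+\Phi$ for every $\xi\in\R^n$, and $(d/\delta)^2\lesssim\Phi$. On $\{2d<w\le4d\}$ this gives $|Df(\nabla w)|w+w^2\lesssim\delta(E(\nabla w)+\Phi)$. By \eqref{levelset},
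$$\int_{B_\rho\cap\{2d<w\le4d\}}\bigl(|Df(\nabla w)|w+w^2\bigr)\lesssim\delta\,\frac\Phi s\int_{B_R\cap\{d<w\le4d\}}E(\nabla w).$$
Since $\Phi\lesssim\delta^{-q}(d^2+d^q)$ and $a=Y/d^2$,
$$\frac\Phi s\lesssim1+\delta^{-N}(d^{2-q_*}+d^{q-q_*})Y^{\frac p{n-1}}.$$
By \eqref{gap}, the right-hand side is nonincreasing in $d$. Summation over $d=2^j\ell$, $j\ge0$, yields \eqref{sobolev}.
\end{proof}

\section{Proof of Theorem~\ref{T:3}}\label{sec:T3}

We begin with the estimate for the stress. It requires no relation between $p$ and $q$.

\begin{proposition}\label{P:stress}
Let $f$ be smooth and let $u$ be a smooth solution of \eqref{eq} near $\overline{Q_1}$. Let $\frac12\le\rho<R\le1$ and $\theta,H\ge1$, and suppose that in $Q_R$
\begin{equation}\label{modulus}
|u|\le H,\qquad|u(x,t)-u(y,t)|\le H|x-y|^{1-\frac1\theta}\quad(x\ne y).
\end{equation}
Then there is $C\ge1$, depending only on the data, $\theta$ and $H$, such that for all $\lambda\ge C(R-\rho)^{1-q}$
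\begin{equation}\label{stress}
|Q_\rho\cap\{|\sigma|>\lambda\}|\le C\lambda^{-2-\frac{2\theta}{q-1}}\int_{Q_R}\Bigl(|\partial_tu|^2+\frac{|\sigma|^2}{(R-\rho)^2}\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
Set $\tau:=K\lambda^{-1-\frac\theta{q-1}}$. If $K$ is large, depending on the data, $\theta$ and $H$, then
\begin{equation}\label{choicetau}
\tau f^*(\xi)>H|\tau\xi|^{1-\frac1\theta}\qquad\mbox{whenever }|\xi|>\lambda.
\end{equation}
Indeed, $\lambda\ge1$, and by \eqref{dual} the quotient of the two sides is at least $cH^{-1}\tau^{\frac1\theta}\lambda^{\frac1{q-1}+\frac1\theta}=cH^{-1}K^{1/\theta}$. We fix such a $K$. By the lower bound on $\lambda$, with $C$ large,
\begin{equation}\label{small}
\tau\le\tau\lambda\le\frac{R-\rho}{4H}.
\end{equation}

\step1 A one-sided bound for the time derivative.

On $\overline{Q_R}$ define
$$v(x,t):=\max_{-R^2\le s\le t}\Bigl(u(x,s)-\frac{t-s}\tau\Bigr)\ge u(x,t),\qquad D:=Q_R\cap\{v>u\}.$$
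Each $v(\cdot,t)$ is semiconvex and satisfies the second inequality in \eqref{modulus}. If $t>-\rho^2$, the maximum is not attained at $s=-R^2$, since $(R^2-\rho^2)/\tau\ge4H$ by \eqref{small}. Hence
\begin{equation}\label{onesided}
\tau\,\partial_tu(x,s)\ge-1\qquad\mbox{for every maximizing $s$, if $t>-\rho^2$.}
\end{equation}
For fixed $x$, let $(t_1,t_2)$ be a component of $\{t:(x,t)\in D\}$. Then $u(x,t_2)+t_2/\tau\le u(x,t_1)+t_1/\tau$. By the Cauchy--Schwarz inequality, $t_2-t_1\le\tau^2\int_{t_1}^{t_2}|\partial_tu(x,t)|^2\,dt$. Therefore
\begin{equation}\label{badset}
|D|\le\tau^2\int_{Q_R}|\partial_tu|^2 .
\end{equation}

\step2 The contact map.

Fix $t\in(-\rho^2,0)$, write $v=v(\cdot,t)$, and let $D_t$ be the slice of $D$ at time $t$. Choose $\zeta\in C_c^\infty(B_{(\rho+R)/2})$ with $0\le\zeta\le1$, $\zeta=1$ in $B_\rho$ and $|\nabla\zeta|^2+|\nabla^2\zeta|\lesssim(R-\rho)^{-2}$. Put $\eta:=\zeta^2$. Let $\Gamma$ be the compact set of all points which, for some $y\in\supp\zeta$, maximize
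$$x\mapsto v(x)-\tau f^*\Bigl(\frac{x-y}\tau\Bigr)\qquad\mbox{over }\overline{B_R}.$$
Let $x,y$ be such a pair and $\xi:=(x-y)/\tau$. Comparison with the point $y$ gives $\tau f^*(\xi)\le v(x)-v(y)$. So $|\xi|\le\lambda$ by \eqref{choicetau}, and $\Gamma\subset B_R$ by \eqref{small}.

Let $s=s(x)$ be a maximizing time in the definition of $v(x,t)$. Up to additive constants, $v$ is touched at $x$ from below by $u(\cdot,s)$ and from above by $\tau f^*((\cdot-y)/\tau)$. Hence $v$ is differentiable at $x$ and $\nabla v(x)=\nabla u(x,s)=Df^*(\xi)$. In other words,
\begin{equation}\label{contact}
y=T(x):=x-\tau Df(\nabla v(x)),\qquad|Df(\nabla v(x))|\le\lambda .
\end{equation}
In particular, $T(\Gamma)=\supp\zeta$.

Both touching functions have Hessians that are bounded independently of $x$. Thus $v$ differs from its tangent plane at $x\in\Gamma$ by at most a fixed multiple of $|\cdot-x|^2$, and so $\nabla v$ and $T$ are Lipschitz on $\Gamma$. The Lipschitz constant will not enter the estimates. By Alexandrov's theorem (see \cite[Chapter~6]{EG}), at a.e.\ $x\in\Gamma$ the function $v$ is twice differentiable and the approximate differential of $T$ is
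$$\nabla T={\rm Id}-\tau A\nabla^2v,\qquad A:=D^2f(\nabla v(x))=D^2f(\nabla u(x,s)).$$
Since $D^2f^*(\xi)=A^{-1}$, the two touching functions give $\nabla^2u(x,s)\le\nabla^2v(x)\le(\tau A)^{-1}$. Therefore $\nabla T$ is similar to the nonnegative symmetric matrix ${\rm Id}-\tau A^{1/2}\nabla^2v\,A^{1/2}$. We apply $\kappa\le e^{\kappa-1}$ to its eigenvalues and use the equation at $(x,s)$:
\begin{equation}\label{jacobian}
0\le\det\nabla T(x)\le e^{-\tau\tr(A\nabla^2v(x))}\le e^{-\tau\tr(A\nabla^2u(x,s))}=e^{-\tau\partial_tu(x,s)} .
\end{equation}

\step3 The contact set almost fills the ball.

Write $\sigma=\sigma(\cdot,t)$, $g:=\partial_tu(\cdot,t)=\dv\sigma$ and $\Theta:=g^2+(R-\rho)^{-2}|\sigma|^2$. On $\Gamma\cap D_t$ we only use $\det\nabla T\le e$, which follows from \eqref{onesided} and \eqref{jacobian}. On $\Gamma_0:=\Gamma\setminus D_t$ we may take $s=t$. There we have $T(x)=x-\tau\sigma$, $|\sigma|\le\lambda$ and $\tau g\ge-1$. The area formula yields
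\begin{equation}\label{area}
\int_{B_R}\eta\le\int_{\Gamma_0}\eta(x-\tau\sigma)\,e^{-\tau g}\,dx+e\,|D_t|.
\end{equation}
On $\Gamma_0$ write $e^{-\tau g}=1+a$ and $\eta(x-\tau\sigma)=\eta(x)+b$. Since $\tau g\ge-1$, Taylor's theorem gives
$$|a|\le2\tau|g|,\quad a\le-\tau g+\tau^2g^2,\qquad|b|\lesssim\frac{\tau|\sigma|}{R-\rho},\quad b\le-\tau\sigma\cdot\nabla\eta+C\frac{\tau^2|\sigma|^2}{(R-\rho)^2}.$$
So the integrand on the right of \eqref{area} is $\eta+\eta a+b+ab\le\eta-\tau\dv(\eta\sigma)+C\tau^2\Theta$. Because $\int_{B_R}\dv(\eta\sigma)=0$, we arrive at
$$\int_{B_R\setminus\Gamma_0}\eta\le\tau\int_{B_R\setminus\Gamma_0}\dv(\eta\sigma)+C\tau^2\int_{B_R}\Theta+e\,|D_t| .$$
Now $\tau|\dv(\eta\sigma)|\le\tau\zeta(|g|+2|\nabla\zeta||\sigma|)\le\frac12\eta+C\tau^2\Theta$, and we can absorb the term $\frac12\eta$. As $|\sigma|\le\lambda$ on $\Gamma_0$,
$$|B_\rho\cap\{|\sigma(\cdot,t)|>\lambda\}|\le\int_{B_R\setminus\Gamma_0}\eta\lesssim\tau^2\int_{B_R}\Theta+|D_t|.$$
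Integrating in $t$ and using \eqref{badset}, we obtain \eqref{stress}.
\end{proof}

Theorem~\ref{T:3} will follow by approximation from the next a priori estimate.

\begin{theorem}\label{T:apriori}
Let $f$ be smooth and let $u$ be a smooth solution of \eqref{eq} near $\overline{Q_1}$ with $|u|\le L$ in $Q_1$. There is $C$, depending only on the data and $L$, such that
\begin{equation}\label{apriori1}
\sup_{-1/4<t<0}\int_{B_{1/2}}f(\nabla u)+\int_{Q_{1/2}}\Bigl(|\partial_tu|^2+|\sigma|^2+\jp{\nabla u}^{2p-4}|\nabla^2u|^2\Bigr)\le C.
\end{equation}
If \eqref{gap} holds, then also $\|\nabla u\|_{L^\infty(Q_{1/2})}\le C$.
\end{theorem}

\begin{proof}
Let $W$ and $S$ be as in Lemma~\ref{L:cacc}. We call a nonnegative function \emph{controlled} if, for every $\rho<1$, its integral over $Q_\rho$ is bounded in terms of the data, $L$, $\rho$ and the exponents involved. We say that $({\rm H}_\theta)$ holds if, for every $R<1$, \eqref{modulus} is valid in $Q_R$ with $H$ depending only on the data, $L$, $\theta$ and $R$. Clearly $({\rm H}_1)$ holds, even for $R=1$.

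\step1 We claim that $|\sigma|^2$ and $|\partial_tu|^2$ are controlled.

Put $X(r):=\int_{Q_r}|\sigma|^2$ and let $\frac12\le\rho<R\le1$. Apply Proposition~\ref{P:stress} with $\theta=1$ between the radii $\rho$ and $\frac{\rho+R}2$, and \eqref{cacct} between $\frac{\rho+R}2$ and $R$. For $\lambda\ge C(R-\rho)^{1-q}$, with constants depending on the data and $L$, this gives
$$X(\rho)\le|Q_1|\lambda^2+\int_\lambda^\infty2\mu\,|Q_\rho\cap\{|\sigma|>\mu\}|\,d\mu\le C\lambda^2+\frac{C\lambda^{-\frac2{q-1}}}{(R-\rho)^2}X(R).$$
Taking for $\lambda$ a large multiple of $(R-\rho)^{1-q}$, we find
$$X(\rho)\le\tfrac12X(R)+C(R-\rho)^{2-2q}.$$
Since $X(1)<\infty$, the standard iteration lemma \cite[Lemma~6.1]{Giu} gives $X(\rho)\le C(1-\rho)^{2-2q}$. The claim and \eqref{apriori1} now follow from \eqref{cacct} and from the second bound in \eqref{caccx} with $\beta=p-2$.

\step2 We claim that $({\rm H}_\theta)$ implies $({\rm H}_{\theta'})$ whenever
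\begin{equation}\label{improve}
1<\theta'<\frac{p+\gamma(\theta)}n,\qquad\mbox{where }\gamma(\theta):=\frac{2\theta(p-1+\theta)}{q-1}.
\end{equation}
Assume $({\rm H}_\theta)$ and fix $s\in(2,2+\frac{2\theta}{q-1})$. By Proposition~\ref{P:stress} and Step~1, $S^s$ is controlled. Define
$$\gamma_0:=0,\qquad\gamma_{j+1}:=\Bigl(1-\frac2s\Bigr)\bigl(\gamma_j+2(p-1+\theta)\bigr).$$
We show by induction that $S^2W^{\gamma_j}$ is controlled. For $j=0$ this is Step~1. If it holds for $j$, then \eqref{caccx} with $\beta=p-2+\gamma_j$ shows that $W^{2p-4+\gamma_j}|\nabla^2u|^2$ is controlled. By Lemma~\ref{L:interp}, applied at each time,
\begin{equation}\label{Wint}
W^{\gamma_j+2(p-1+\theta)}\quad\mbox{is controlled.}
\end{equation}
H\"older's inequality with exponents $\frac s2$ and $\frac s{s-2}$ completes the induction.

By \eqref{caccx}, we thus have a bound for $\sup_{-\rho^2<t<0}\int_{B_\rho}W^{p+\gamma_j}$ for every $j$ and every $\rho<1$. Now $\gamma_j\to(s-2)(p-1+\theta)$. So we can choose $s$ and $j$ with $p+\gamma_j\ge n\theta'$. Morrey's embedding $W^{1,n\theta'}\subset C^{0,1-1/\theta'}$ gives $({\rm H}_{\theta'})$.

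\step3 From now on assume \eqref{gap}. We claim that $({\rm H}_\theta)$ holds for some $\theta>d:=\frac{q-p}2$ depending only on the data.

If $d<1$, we take $\theta=1$. Otherwise let $1\le\theta\le d$. Condition \eqref{gap} reads $p\ge(n-1)d$, and $q-1=p-1+2d$. Hence
$$p-(n-1)\theta\ge d-\theta,\qquad\gamma(\theta)-\theta=\theta\,\frac{p-1-2(d-\theta)}{q-1}.$$
Adding these and using $2\theta\le q-1$, we obtain
$$p+\gamma(\theta)-n\theta\ge(d-\theta)\Bigl(1-\frac{2\theta}{q-1}\Bigr)+\theta\,\frac{p-1}{q-1}\ge\frac{p-1}{q-1}.$$
Thus \eqref{improve} holds for $\theta'=\theta+\frac{p-1}{2n(q-1)}$. Starting from $\theta=1$, we exceed $d$ after finitely many applications of Step~2.

\step4 Conclusion.

Fix $\theta$ as in Step~3. Then $2(p-1+\theta)>q$, so $W^q$ is controlled by \eqref{Wint} with $j=0$. If $W^{\beta+q}$ is controlled for some $\beta\ge0$, then so is $W^{\beta+p+2\theta}$, by the first bound in \eqref{caccx} and Lemma~\ref{L:interp}. Since $p+2\theta>q$, every power of $W$ is controlled.

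We finish with Moser's iteration. Let $\chi:=1+\frac2n$. The parabolic Sobolev inequality for $W^{(\beta+2)/2}$, combined with \eqref{caccx} and $W^{p-2}\ge1$, gives
$$\int_{Q_\rho}W^{\chi(\beta+2)}\lesssim\Bigl(\frac{(\beta+2)^5}{(R-\rho)^2}\int_{Q_R}W^{\beta+q}\Bigr)^\chi .$$
The exponents $P_j:=\frac12(n+2)(q-2)+q\chi^j\ge q$ satisfy $P_{j+1}=\chi(P_j-q+2)$. With $\rho_j:=\frac12+2^{-j-2}$ and $I_j:=\int_{Q_{\rho_j}}W^{P_j}$, we obtain $I_{j+1}\le(C^{j+1}I_j)^\chi$. Therefore
$$\|W\|_{L^\infty(Q_{1/2})}^q\le\limsup_{j\to\infty}I_j^{\chi^{-j}}\lesssim I_0,$$
and $I_0$ is bounded because $W^{P_0}$ is controlled.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:3}]
By scaling and covering, we may assume $U:=B_2\times(-4,4)\Subset\Omega_I$ and prove the estimates in $Q_{1/2}$. Let $|u|\le L$, and let the index $\e$ again denote mollification in space and time, so that $\partial_tu_\e=\dv\sigma_\e$.

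\step1 We claim that the nonnegative functions $R_\e:=f(\nabla u_\e)+f^*(\sigma_\e)-\sigma_\e\cdot\nabla u_\e$ tend to zero in $L^1(U)$.

Let $0\le\eta\in C_c^\infty(\Omega_I)$ equal one on $U$. We use Jensen's inequality for the first two terms of $R_\e$, and the equation for $u_\e$, tested with $\eta u_\e$, for the third:
$$\int\eta R_\e\le\int\eta\,(E(\nabla u))_\e+u_\e\,\sigma_\e\cdot\nabla\eta-\tfrac12u_\e^2\,\partial_t\eta\ \longrightarrow\ \int\eta E(\nabla u)+u\,\sigma\cdot\nabla\eta-\tfrac12u^2\partial_t\eta .$$
The limit is nonpositive by \eqref{energyineq}, with $G(s)=\frac12s^2$ for $|s|\le L$.

\step2 Approximation by smooth solutions.

Let $\phi_\delta$ be a radial mollifier supported in $B_\delta$ and set $F_\e:=f*\phi_\delta+\delta\jp\cdot^q$. Then $F_\e\ge f$ by convexity. We choose $\delta=\delta(\e)\le\e$ so small that $\int_U(F_\e-f)(\nabla u_\e)\le\e$. After subtracting its tangent plane at the origin, which tends to zero with $\e$, $F_\e$ satisfies Assumption~\ref{ass} with constants depending only on the data.

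Moreover, $F_\e$ is smooth and has nondegenerate standard $q$-growth. By \cite[Chapter~2]{Lions}, there is a weak solution $w_\e\in L^q(-4,4;W^{1,q}(B_2))$ of $\partial_tw_\e=\dv DF_\e(\nabla w_\e)$ in $U$ with $w_\e=u_\e$ on the parabolic boundary. By the maximum principle, $|w_\e|\le L$. Its gradient is locally bounded, for instance by (A) with $p=q$, so $w_\e$ is smooth in $U$ by \cite{LSU}. Thus Theorem~\ref{T:apriori} applies to $w_\e$ uniformly in $\e$.

We test the difference of the equations for $w_\e$ and $u_\e$ with $w_\e-u_\e$. By convexity of $F_\e$ and Young's inequality,
\begin{align*}
\frac d{dt}\,\frac12\int_{B_2}|w_\e-u_\e|^2&=\int_{B_2}(\sigma_\e-DF_\e(\nabla w_\e))\cdot(\nabla w_\e-\nabla u_\e)\\
&\le\int_{B_2}f^*(\sigma_\e)+f(\nabla w_\e)-\sigma_\e\cdot\nabla u_\e+F_\e(\nabla u_\e)-F_\e(\nabla w_\e)\\
&\le\int_{B_2}R_\e+(F_\e-f)(\nabla u_\e).
\end{align*}
By Step~1, $w_\e\to u$ in $L^2(U)$. This proves (ii). By \eqref{apriori1}, $\nabla^2w_\e$ is bounded in $L^2(Q_{1/2})$, so $\nabla w_\e\to\nabla u$ in $L^2(Q_{1/2})$ by interpolation. Now (i) follows from \eqref{apriori1}, Fatou's lemma and weak lower semicontinuity.
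\end{proof}

\section{Proof of Theorem~\ref{T:1}}\label{sec:T1}

In view of Theorem~\ref{T:3}, it remains to prove local boundedness.

\begin{theorem}\label{T:bounded}
Assume \eqref{gap}, let $u$ be an energy solution of \eqref{eq}, and let $Q_1\Subset\Omega_I$. Then $u\in L^\infty(Q_{1/2})$. If $q<q_*$, the bound depends only on the data and on an upper bound for $\sup_{-1<t<0}\int_{B_1}u^2+\int_{Q_1}E(\nabla u)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{T:1}]
By Theorem~\ref{T:bounded} and scaling, $u$ is locally bounded, with the stated dependence if $q<q_*$. Apply Theorem~\ref{T:3}(ii) on cylinders compactly contained in $\Omega_I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:bounded}]
Since $-u$ is an energy solution for the integrand $f(-\,\cdot)$, it suffices to bound $u$ from above.

\step1 We claim that
\begin{equation}\label{tail}
\omega(k):=\int_{Q_{7/8}\cap\{u>k\}}\bigl(|\sigma|u+u^2\bigr)\to0\qquad\mbox{as }k\to\infty .
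\end{equation}
This needs an argument, because $\sigma\in L^{q'}$ while $u$ is not yet known to lie in $L^q$. Let $Y:=1+\sup_{-1<t<0}\int_{B_1}u^2$. Apply Lemma~\ref{L:sobolev} to $w=u(\cdot,t)$ and integrate in time. For $\delta\le\frac18$ and $\ell\ge1$ with $Y\le c_0\delta^n\ell^2$, we find
$$\omega(2\ell)\lesssim\delta\Bigl(1+\delta^{-N}\ell^{q-q_*}Y^{\frac p{n-1}}\Bigr)\int_{Q_1}E(\nabla u)<\infty.$$
Hence \eqref{tail} follows by dominated convergence. If $q<q_*$, we may choose first $\delta$ small and then $\ell$ large. In this case the rate in \eqref{tail} depends only on the quantities listed in the theorem.

\step2 Energy estimate.

For $k>0$ and $r\le1$ put
$$X(k,r):=\sup_{-r^2<t<0}\int_{B_r}(u-k)_+^2+\int_{Q_r\cap\{u>k\}}E(\nabla u).$$
Let $\frac12\le\rho<R\le\frac78$. Choose admissible functions $G_j$ which vanish on $(-\infty,k]$ and satisfy $G_j''\uparrow1_{(k,\infty)}$. In \eqref{energyineq} we take $G=G_j$, and for $\eta$ the product of a cut-off function between $Q_\rho$ and $Q_R$ and an approximation of $1_{\{t<t_1\}}$, $t_1<0$. Since $0\le G_j'(u)\le(u-k)_+$ and $G_j(u)\uparrow\frac12(u-k)_+^2$, monotone convergence yields
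\begin{equation}\label{DG}
X(k,\rho)\lesssim\frac1{R-\rho}\int_{Q_R}\bigl(|\sigma|(u-k)_++(u-k)_+^2\bigr).
\end{equation}
In particular, $X(k,\frac34)\lesssim\omega(k)$.

\step3 We claim that there is $\e_0>0$, depending only on the data, such that $X(k,\frac34)\le\e_0$ implies $u\le k+1$ in $Q_{1/2}$.

Together with Steps~1 and~2, this proves the theorem. For $i\ge0$ set
$$k_i:=k+1-2^{-i},\qquad\rho_i:=\tfrac12+2^{-i-2},\qquad\rho_i':=\rho_i-2^{-i-4},\qquad X_i:=X(k_i,\rho_i).$$
Fix $b\ge2^{n+2}$ with $b^{\frac p{n-1}}\ge2^{N+q_*}$. We show by induction that $X_i\le\e_0b^{-i}$.

Suppose this holds for some $i$, and let $\e\in(0,\frac1{16}]$. For a.e.\ $t\in(-\rho_i^2,0)$, we apply Lemma~\ref{L:sobolev} between the radii $\rho_i'$ and $\rho_i$ with
$$w=u(\cdot,t)-k_i,\qquad\ell=2^{-i-2},\qquad\delta=\e2^{-i},\qquad Y=\e_0b^{-i}.$$
This is allowed if $16\e_0\le c_0\e^n$. Note that $\{w>2\ell\}=\{u>k_{i+1}\}$. Combining \eqref{sobolev} with \eqref{DG} between $\rho_{i+1}$ and $\rho_i'$, we get
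$$X_{i+1}\le C_1\e\Bigl(1+\e^{-N}2^{(N+q_*)i}(\e_0b^{-i})^{\frac p{n-1}}\Bigr)X_i\le C_1\e\Bigl(1+\e^{-N}\e_0^{\frac p{n-1}}\Bigr)X_i,$$
where $C_1$ depends only on the data. Choose $\e$ with $2C_1\e\le b^{-1}$. Then choose $\e_0$ with $16\e_0\le c_0\e^n$ and $\e_0^{p/(n-1)}\le\e^N$. This gives $X_{i+1}\le b^{-1}X_i$ and closes the induction. Hence $X_i\to0$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
The integrands $f_j(z):=f(z)+\frac1j|z|^q$ satisfy Assumption~\ref{ass} uniformly in $j$. Write $E_j(z):=Df_j(z)\cdot z$. By \cite[Chapter~2]{Lions}, the corresponding equations have solutions $u_j\in g+L^q(I;W_0^{1,q}(\Omega))$ with $u_j(0)=g(0)$. They are energy solutions by Lemma~\ref{L:examples}(i). We test with $u_j-g$ and use $Df_j(z)\cdot\nabla g\le\frac12E_j(z)+\frac12f_j(2\nabla g)$ and $|z|^p\lesssim E_j(z)$. This gives
$$\|(u_j-g)(t)\|_{L^2(\Omega)}^2+\int_0^t\!\int_\Omega E_j(\nabla u_j)\le C\int_0^t\Bigl(1+\|\nabla g\|_{L^q(\Omega)}^q+\|\partial_tg\|_{W^{-1,p'}(\Omega)}^{p'}\Bigr)$$
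with $C$ independent of $j$ and $t$.

By Theorem~\ref{T:1}, $u_j$ and $\nabla u_j$ are locally bounded, uniformly in $j$. Hence $u_j$ and its spatial difference quotients locally solve linear parabolic equations with uniform ellipticity constants. By the De Giorgi--Nash theorem \cite{LSU}, $u_j$ and $\nabla u_j$ are locally H\"older continuous, uniformly in $j$. A subsequence converges weakly in $L^p(I;W^{1,p}(\Omega))$, and locally uniformly together with the gradients. The limit has the required properties.
\end{proof}

\section{Proof of Theorem~\ref{T:2}}\label{sec:T2}

Let $q>q_*$, so that $q>p\ge2$. Then \eqref{modelf} defines an even $C^2$ function which satisfies Assumption~\ref{ass}. We write $x=(x',x_n)$ and take $\Omega:=\{|x'|<1\}\times(1,2)$ and $I:=(-1,1)$. The solution will be forced to blow up by an explicit subsolution.

\begin{proof}[Proof of Theorem~\ref{T:2}]
For $-1\le t<0$ and a constant $K\ge1$, set
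$$\mu:=|t|^{-\frac1{q-2}}\ge1,\qquad r:=\mu^{1-\frac qp}\le1,\qquad\psi(x,t):=\mu\Bigl(Kx_n^2-\frac{|x'|^2}{r^2}\Bigr).$$
Note that $\mu'=\mu^{q-1}/(q-2)$, that $(\mu/r)^p=\mu^q$, and that $\mu/r^2$ is increasing in $t$.

\step1 We claim that, for $K$ large,
\begin{equation}\label{subsol}
\partial_t\psi\le\dv Df(\nabla\psi)\qquad\mbox{in }\{\psi>0\}.
\end{equation}
In $\{\psi>0\}$ we have $|x'|\le2\sqrt Kr$, and therefore $\jp{\nabla\psi}\le9K\mu/r$. Also $\nabla^2\psi\ge-2\mu r^{-2}\,{\rm Id}$. Hence
\begin{align*}
\partial_t\psi&\le\tfrac{4}{q-2}K\mu^{q-1},\\
\dv\bigl(\jp{\nabla\psi}^{p-2}\nabla\psi\bigr)&\ge-2n(p-1)\Bigl(\frac{9K\mu}r\Bigr)^{p-2}\frac\mu{r^2}=-2n(p-1)(9K)^{p-2}\mu^{q-1},\\
\partial_n\bigl(|\partial_n\psi|^{q-2}\partial_n\psi\bigr)&=(q-1)(2K\mu)^{q-1}x_n^{q-2}\ge K^{q-1}\mu^{q-1}.
\end{align*}
Since $q-1>\max\{1,p-2\}$, \eqref{subsol} holds for some $K=K(n,p,q)$, which we fix.

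\step2 The boundary data have finite energy.

Let $g:=\psi_+$ for $t<0$ and $g:=0$ for $t\ge0$. For $t<0$, the support of $g(\cdot,t)$ has measure $\lesssim r^{n-1}$, and
$$g\lesssim\mu,\qquad|\nabla g|^p+|\partial_ng|^q+|\partial_tg|^{q'}\lesssim\mu^q .$$
The assumption $q>q_*$ says precisely that
$$\mu^2r^{n-1}=\mu^{2-(n-1)\frac{q-p}p}=|t|^\nu\qquad\mbox{for some }\nu>0 .$$
Thus $g\in C([-1,1];L^2(\Omega))$. Moreover, $\mu^qr^{n-1}=|t|^{\nu-1}$ is integrable, so $\nabla g\in L^p(\Omega_I)$, $\partial_ng\in L^q(\Omega_I)$ and $\partial_tg\in L^{q'}(\Omega_I)$.

\step3 Conclusion.

Let $\mathcal V$ be the reflexive space of all $v\in L^p(I;W^{1,p}_0(\Omega))$ with $\partial_nv\in L^q(\Omega_I)$. Poincar\'e's inequality in the variable $x_n$ gives $\mathcal V\subset L^q(\Omega_I)$, so $\partial_tg\in\mathcal V'$. By Step~2, the operator $v\mapsto-\dv Df(\nabla g+\nabla v)$ from $\mathcal V$ to $\mathcal V'$ is bounded, continuous, monotone and coercive. The theory of monotone operators \cite[Chapter~2, Section~1]{Lions} provides a unique weak solution $u\in(g+\mathcal V)\cap C([-1,1];L^2(\Omega))$ of \eqref{eq} with $u(-1)=g(-1)$. We have $E(\nabla u)\in L^1(\Omega_I)$, and $u$ is an energy solution by Lemma~\ref{L:examples}(i).

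Let $-1<t_1<0$. On $\overline\Omega\times[-1,t_1]$, the function $\psi$ is smooth and $g\ge0$ is Lipschitz. Testing \eqref{eq} with $\min\{u,0\}$ shows that $u\ge0$ there. Consequently $(\psi-u)_+$ vanishes outside $\{\psi>0\}$, and it also vanishes on the parabolic boundary. We test \eqref{subsol} and \eqref{eq} with this function and use the monotonicity of $Df$ to obtain $u\ge\psi$ in $\Omega\times(-1,t_1)$.

Since $t_1<0$ was arbitrary,
$$u(x,t)\ge\tfrac12|t|^{-\frac1{q-2}}\qquad\mbox{for a.e.\ $(x,t)\in\Omega_I$ with $t<0$ and $|x'|\le\tfrac12r(t)$}.$$
Hence $u$ is unbounded near each of the interior points $(0,x_n,0)$, $1<x_n<2$. As $u\in L^\infty(I;L^2(\Omega))$, the same is true of $\nabla u$.
\end{proof}

\end{document}
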